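\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Nm}{\mathrm{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{On the effective Mordell conjecture for hyperelliptic curves and the formula of Birch and Swinnerton-Dyer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
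We construct, for an abelian variety over a number field containing $\sqrt{-1}$ and for every prime $\ell$, twists whose $\ell^\infty$-Selmer groups are finite and small. Nothing is assumed about the image of Galois.

With these twists and modular symbols, we show that the formula of Birch and Swinnerton-Dyer in rank 0 implies a computable bound for the heights of modular abelian varieties of $\GL_2$-type with everywhere good reduction. No parametrisation by a Shimura curve is needed.

Finally we reduce the effective Mordell conjecture, for all hyperelliptic curves over all number fields, to that formula and the modularity of abelian surfaces with quaternionic multiplication. The results on heights remain conditional on these conjectures.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a smooth projective curve $C$ of genus at least 2 over a number field $F$. Faltings \cite{Fa} proved that $C(F)$ is finite, and the effective Mordell conjecture asks for a computable bound on the heights of its points. To our knowledge this is open already in genus 2, and we do not prove it unconditionally. We prove that for hyperelliptic curves it follows from two conjectures on $L$-functions.

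\medskip
\noindent{\bf (BSD)} If $X$ is an abelian variety over a number field $K$, with $X(K)$ finite and $L(X,s)$ entire, then $\Sha(X)$ is finite and $L(X,1)$ is given by the formula of Birch and Swinnerton-Dyer (see (\ref{bsd})).

\medskip
\noindent{\bf (Mod)} An abelian surface over a totally complex number field $K$ with everywhere good reduction, with quaternionic multiplication over $K$, and without potential complex multiplication, is modular (see Section \ref{heights}).

\medskip
Neither conjecture asserts an inequality, or the existence of a variety or of an algebraic cycle. Our results are the following.

\begin{enumerate}
\item The existence of twists with small $\ell^\infty$-Selmer groups for every $\ell$ (see Theorem \ref{twists}). This is unconditional.

\item Under (BSD), a bound for the Faltings height of a modular abelian variety of $\GL_2$-type in terms of a computable automorphic period (see Theorem \ref{height}).

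\item Two reductions:

- of the effective Mordell conjecture for hyperelliptic curves, and so for all curves of genus 2, over all number fields, to (BSD) and (Mod) (see Theorem \ref{mordell});

- of the effective Shafarevich conjecture for abelian varieties of $\GL_2$-type with potentially good reduction, over totally real fields of any degree, to (BSD) alone (see Theorem \ref{real}).
\end{enumerate}

The method has three steps.

- Modular symbols give a period $\Omega$ with respect to which all twisted central values of a modular $A$ are integral. By (BSD), a power of the ratio $r$ of $\Omega$ to the N\'eron period of $A$ is rational. Moreover a large power of $\ell$ in the numerator of $r$ makes the $\ell$-part of $\Sha$, or of the Tamagawa numbers, large for \emph{every} twist of rank 0. Bounding the height amounts to bounding $r$ from above.

- We cannot bound the whole of $\Sha$ for any one twist. But $r$ does not depend on the twist, so we may change the twist each time we change $\ell$. We choose a character of large $\ell$-power order, whose Selmer group can be controlled by Galois cohomology.

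- The control is imperfect at the primes where the Tate module has more stable lattices than the endomorphisms account for. By the isogeny theorem of Masser and W\"ustholz, the total loss is $O((\log h)^2)$, where $h$ is the height. This is negligible against $h$.

\medskip
Height bounds were deduced from modularity over $\Q$ by Murty and Pasten \cite{MP} and by von K\"anel \cite{vK}. Alp\"oge \cite{Al} extended them to totally real fields of odd degree by means of potential modularity, and deduced effective Mordell theorems. All these proofs realise $A$ in the Jacobian of a Shimura curve. No such realisation is known in general for everywhere good $A$ over a totally real field of even degree, or over a field with a complex place. Alp\"oge observes that the case of arbitrary fields would give all hyperelliptic curves, by a theorem of Bogomolov and Tschinkel \cite{BT}, and that it follows from modularity together with the conjectural existence of abelian varieties attached to eigenforms. Section \ref{reductions} follows his reductions. Our contribution is to replace the existence conjecture by (BSD). For arbitrary curves, effectivity follows from an effective $abc$ conjecture \cite{El}, or from the Hodge, Tate and Fontaine--Mazur conjectures together \cite{AL}.

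Goldfeld and Szpiro \cite{GS} used the formula of Birch and Swinnerton-Dyer for twists to bound discriminants, but had to assume a bound on $\Sha$. Relations between N\'eron periods and automorphic periods, up to a rational factor, were conjectured in \cite{Od} and \cite{CW}. The local conditions of Section \ref{sectwists} are variants of the transverse conditions of Mazur and Rubin \cite{MR1}. In \cite{MR2} they use twists of $\ell$-power order to annihilate Selmer groups of simple abelian varieties, for suitable $\ell$, and our silent primes come from there. Trivial primes appear in \cite{HR}. The point of view of a $\mu$-invariant in a tamely ramified direction is that of Kriz and Nordentoft \cite{KN}.

The finiteness of $\Sha$ and the rank part of the conjecture of Birch and Swinnerton-Dyer have recently been announced by OpenAI (see the account in \cite{Ge}). We do not use these results, and we know of no proof of the formula for $L(X,1)$ in the generality that we need.

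\section{Twists with small Selmer groups}\label{sectwists}

In Sections \ref{sectwists} to \ref{heights}, $K$ is a number field of degree $d$ and discriminant $\Delta$ that contains $\sqrt{-1}$. We write $G_K$ for its absolute Galois group and $v_\ell$ for the valuation with $v_\ell(\ell)=1$.

Let $X$ be an abelian variety over $K$. We write $h(X)$ for its stable Faltings height and $c_v(X)$ for its Tamagawa numbers. Let $\kappa(X)$ be the least integer such that every variety $K$-isogenous to $X$ is the target of a $K$-isogeny from $X$ of degree at most $\kappa(X)$. The isogeny theorem (\cite{MW}; \cite[Th\'eor\`eme 1.4]{GR}), which holds over any number field, gives
\begin{equation}\label{isog}
\kappa(X)\le c_0\max(1,h(X))^{c_0},
\end{equation}
with $c_0$ computable from $d$ and $\dim X$.

For a character $\chi$ of $G_K$ of order $m$, put $e(\chi)=[\Q(\zeta_m):\Q]$. Let $X_\chi$ be the twist of $X\otimes\Z[\zeta_m]$ by $\chi$, of dimension $e(\chi)\dim X$. If $\chi$ factors through a cyclic extension $L/K$, then $X_\chi$ is an abelian subvariety of $\Res_{L/K}X$, killed by the cyclotomic polynomial $\Phi_m$ evaluated at a generator of the Galois group \cite{MRS}.

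We call an abelian variety $B/K$ \emph{prepared} if:

- $R=\End_K(B)$ is a maximal order in $R\otimes\Q$;

- there is $\zeta\in R$ with $\Phi_{15}(\zeta)=0$ such that, for every $\ell$, some $\gamma\in G_K$ acts as $\zeta$ on $T_\ell B$ and trivially on $\mu_{\ell^\infty}$.

\noindent The point of the number 15 is that $1-\zeta$ and $\zeta-\zeta^{-1}$ are units of $\Z[\zeta]$.

Any $A/K$ gives rise to a prepared variety. Choose distinct primes $p_1,p_2\equiv1\pmod{15}$, unramified in $K$, above which $A$ has good reduction. Let $\eta$ be the restriction to $G_K$ of a Dirichlet character of conductor $p_1p_2$ whose two components have order 15. For $A_\eta$ we find $\gamma$ in an inertia group above a prime $p_i\ne\ell$. Since $\zeta$ acts like a Galois element, it is central in $\End_K(A_\eta)\otimes\Q$, and so lies in every maximal order. Thus any $B$ isogenous to $A_\eta$ whose endomorphism ring is maximal is prepared. Such a $B$ exists: multiply the Tate modules of $A_\eta$ by a maximal order.

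\begin{theorem}\label{twists}
Let $B$ be prepared, and let $S_0$ be a finite set of primes of $K$ containing its bad primes. There are integers $\mu_\ell\ge0$ with
$$\sum_\ell\mu_\ell\log\ell\le C_1(1+\log\kappa(B))^2,$$
where $C_1$ is computable from $d$, $\dim B$ and $|S_0|$, such that the following holds. For every prime $\ell$ and every $\varepsilon>0$ there is a nontrivial character $\psi$ of $\ell$-power order, locally trivial at $S_0$ and above $\ell$, such that $\Sel_{\ell^\infty}(B_\psi)$ is finite and
$$v_\ell\Big(|\Sel_{\ell^\infty}(B_\psi)|\prod_{v\notin S_0}c_v(B_\psi)\Big)\le(\mu_\ell+\varepsilon)\,e(\psi).$$
\end{theorem}

The proof occupies the remainder of this section.

\subsection{Stable lattices}

Write $R\otimes\Z_\ell=\prod_\lambda R_\lambda$, where each $R_\lambda$ is a maximal order in a simple $\Q_\ell$-algebra. A subscript $\lambda$ denotes the corresponding summand of a module, and $T_\lambda=(T_\ell B)_\lambda$. The radical $\fP_\lambda$ of $R_\lambda$ is principal, and every two-sided fractional ideal is a power of it. The next lemma is a form of a well-known argument of Zarhin.

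\begin{lemma}\label{lattice}
There are integers $k_\ell\ge0$ with $\prod_\ell\ell^{k_\ell}\le\kappa(B)$ such that, for all $\lambda$ above $\ell$:

(i) if $k_\ell=0$, then $B[\fP_\lambda]$ is a simple $R[G_K]$-module;

(ii) an $R[G_K]$-submodule of $B[\ell^{k_\ell+2}]_\lambda$ with an element of order $\ell^{k_\ell+2}$ contains $B[\ell]_\lambda$.
\end{lemma}

\begin{proof}
For each $\ell$ in a finite set, choose one $\lambda$ and one $R[G_K]$-stable lattice $T'_\lambda$ in $T_\lambda\otimes\Q$. Replacing each $T_\lambda$ by $T'_\lambda$ defines a variety $B'$ with a quasi-isogeny to $B$. An isogeny $B\to B'$ of degree at most $\kappa(B)$ gives $\alpha\in(R\otimes\Q)^\times$ with $\alpha T_\lambda\subset T'_\lambda$, the product of the indices being at most $\kappa(B)$. Now $T'_\lambda$ also contains $R_\lambda\alpha R_\lambda T_\lambda$, which is of the form $\fP_\lambda^iT_\lambda$.

Let $k=k_\ell$ be the least integer such that, for all $\lambda$ above $\ell$, every stable lattice contains some $\fP_\lambda^iT_\lambda$ with index at most $\ell^k$. We have shown that $k_\ell$ exists and that $\prod\ell^{k_\ell}\le\kappa(B)$. Part (i) is immediate.

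For (ii), the submodule is $\ell^{-k-2}T'/T_\lambda$ for a stable lattice $T'\subset T_\lambda$ not contained in $\ell T_\lambda$. Choose $i$ with $\ell^kT'\subset\fP_\lambda^iT_\lambda\subset T'$. Then $\fP_\lambda^i\not\subset\ell^{k+1}R_\lambda$. The two-sided ideals are totally ordered, so $T'\supset\ell^{k+1}T_\lambda$, as required.
\end{proof}

Put $w=2\dim B$ and
$$\rho_0=w(w+2|S_0|+3d),\qquad\rho=w(\rho_0+w).$$
We define $\mu_\ell=0$ if $k_\ell=0$ and $\ell>w$, and $\mu_\ell=2\rho^2(k_\ell+2)^2$ otherwise. The bound on $\sum\mu_\ell\log\ell$ follows from $\sum k_\ell\log\ell\le\log\kappa(B)$.

\subsection{Modified Selmer groups}

Fix $\ell$ and the corresponding $\gamma$. Put $\mu=\mu_\ell$ and $J=\mu+2$, and let $S$ consist of $S_0$ and the primes above $\ell$. Let $N>J$ be an integer, to be chosen at the end. Put $K_N=K(B[\ell^N],\mu_{\ell^N})$ and $G_N=G_{K_N}$. We write $M^*$ for the Cartier dual of $M$, and write the pairing $\langle\ ,\ \rangle$ additively.

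By a \emph{module} we mean a $G_K$-subquotient of $B[\ell^J]$ or of $B[\ell^J]^*$. The element $\gamma$ is central in $\mathrm{Gal}(K_N/K)$, and $\gamma-1$ is bijective on every module $M$. Hence $H^0(K,M)=0$ and $H^1(K_N/K,M)=0$. We may therefore regard a class in $H^1(K,M)$ as a $G_K$-equivariant homomorphism $G_N\to M$.

A prime $q\notin S$ is \emph{trivial} if it splits completely in $K_N$. Choose at such a prime a Frobenius element $\phi_q$ and a generator $\tau_q$ of tame inertia. Then $x\mapsto(x(\phi_q),x(\tau_q))$ identifies $H^1(K_q,M)$ with $M\oplus M$. Up to a unit, the local Tate pairing is
$$\langle x(\phi_q),y(\tau_q)\rangle-\langle x(\tau_q),y(\phi_q)\rangle.$$
(For $\ell=2$ this uses $N>J$.) Given $\sigma\in G_N$ and finitely many global classes $x$, Chebotarev's theorem provides infinitely many trivial primes $q$ where these classes are unramified and $x(\phi_q)=x(\sigma)$. We say that such a $q$ \emph{represents} $\sigma$.

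A \emph{modification} $\cF$ is a finite set $Q$ of trivial primes together with integers $b_q$ for $q\in Q$. It imposes the local conditions
\begin{equation}\label{local}
x(\tau_q)=b_q\,x(\phi_q)\qquad(q\in Q).
\end{equation}
The orthogonal complement of (\ref{local}) is the same condition for $M^*$. When $b_qM=0$, it is the unramified condition.

For $M\subset B[\ell^J]$, let $\Sel_\cF(M)$ be the group of classes that are unramified outside $S\cup Q$, satisfy (\ref{local}), and vanish in $H^1(K_v,B)$ for $v\in S$. Let $\Sel_\cF(M^*)$ be the dual Selmer group. All the groups $\Sel_\cF(M)$ are subgroups of $\Sel_\cF(B[\ell^J])$, and $\Sel_\cF(B[\ell^j])$ is its $\ell^j$-torsion. The same holds for the dual groups $\Sel_\cF(B[\ell^j]^*)$, since by local duality they are the corresponding groups for $B^\vee$.

\begin{lemma}\label{euler}
If $M$ is $B[\fP_\lambda]$, or $B[\ell^j]_\lambda$ with $j\le J$, then $|\Sel_\cF(M)|=|\Sel_\cF(M^*)|$.
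\end{lemma}

\begin{proof}
The module $M$ is the kernel of an element $\alpha\in R_\lambda$ on $B[\ell^\infty]_\lambda$. By the Greenberg--Wiles formula \cite[8.7.9]{NSW}, the quotient of the two orders is the product over all places of $|\mathcal L_v|/|H^0(K_v,M)|$, where $\mathcal L_v$ is the local condition.

The infinite places contribute $|M|^{-d/2}$, and the primes outside $S$ contribute 1. Since $B(K_v)[\ell^\infty]$ is finite, a prime $v\in S$ contributes the order of the kernel of $\alpha$ on $(B(K_v)\otimes\Q_\ell/\Z_\ell)_\lambda$. The product of these orders is $|\det\alpha|_\ell^{-1}$, the determinant being taken on $(\Lie B\otimes_\Q\Q_\ell)_\lambda$.

Over each simple factor of the centre of $R\otimes\Q$, the dimension of $\Lie B$ is $d/2$ times that of $H_1(B(\C),\Q)$. Thus $(\Lie B\otimes_\Q\Q_\ell)_\lambda$ and $(T_\lambda\otimes\Q)^{d/2}$ have the same dimension, and so are isomorphic modules over the simple algebra $R_\lambda\otimes\Q$. The primes in $S$ therefore contribute $|M|^{d/2}$.
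\end{proof}

\begin{lemma}\label{pair}
Let $M\subset B[\ell^J]$ be a module, $U\subset H^1(K,M)$ a subgroup stable under $\zeta$, and $y\in H^1(K,M^*)$. Suppose that $\langle x(\sigma),y(\sigma')\rangle\ne0$ for some $x\in U$ and $\sigma,\sigma'\in G_N$. Then this holds for some $x\in U$ and some $\sigma=\sigma'$.
\end{lemma}

\begin{proof}
If not, then $\langle x(\sigma),y(\sigma')\rangle=-\langle x(\sigma'),y(\sigma)\rangle$ for all $x\in U$ and all $\sigma,\sigma'$. Use this first with $\gamma\sigma\gamma^{-1}$ in place of $\sigma$, and then with $\zeta^{-1}x$ in place of $x$. We get
$$\langle\zeta x(\sigma),y(\sigma')\rangle=-\langle\zeta^{-1}x(\sigma'),y(\sigma)\rangle=\langle\zeta^{-1}x(\sigma),y(\sigma')\rangle.$$
As $(\zeta-\zeta^{-1})U=U$, all the pairings vanish, contrary to the hypothesis.
\end{proof}

\begin{prop}\label{small}
There is a modification $\cF$ with $|\Sel_\cF(B[\ell^J])|\le\ell^\mu$, and with $|Q|$ bounded independently of $N$.
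\end{prop}

\begin{proof}
We start from $Q=\emptyset$ and add one prime at a time. At each step, $\cF$ is the current modification and $\cF'$ the new one.

\smallskip
\emph{The case $k_\ell=0$ and $\ell>w$.} Put $W=\bigoplus_\lambda B[\fP_\lambda]$. The group $\Sel_\cF(W)$ is the part of $\Sel_\cF(B[\ell^J])$ killed by the radical of $R\otimes\Z_\ell$. So it suffices to make $\Sel_\cF(W)$ vanish.

Suppose that $\Sel_\cF(B[\fP_\lambda])\ne0$. By Lemma \ref{euler}, the dual Selmer group contains a class $y\neq0$. By Lemma \ref{lattice}(i), the values of the classes in $\Sel_\cF(B[\fP_\lambda])$ generate $B[\fP_\lambda]$. Lemma \ref{pair} now gives a class $x$ in this group and $\sigma\in G_N$ with $\langle x(\sigma),y(\sigma)\rangle\ne0$. Let $q\notin Q$ represent $\sigma$.

Let $V$ be the Selmer group of $W$ for $\cF$, but with no condition at $q$. Let $s,u:V\to W$ be evaluation at $\tau_q$ and at $\phi_q$. Then $\ker s=\Sel_\cF(W)$, and $\ker(s-bu)=\Sel_{\cF'}(W)$ if we take $b_q=b$. By global reciprocity, $s(V)$ is orthogonal to $y(\phi_q)$. Hence $s(x)=0$ and $u(x)\notin s(V)$.

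Choose $z_1,\dots,z_n\in V$ mapping to a basis of $s(V)$. The images of $z_1,\dots,z_n,x$ under $s-bu$ have a minor of size $n+1$ whose coefficient of $b$ is nonzero. As a polynomial in $b$ it has degree at most $w<\ell$, so it is nonzero at some $b\in\F_\ell$. For this $b$ the Selmer group becomes smaller. The number of steps is at most its initial dimension, which does not depend on $N$.

\smallskip
\emph{The remaining case: bounding the number of generators.} For a module $W$ killed by $\ell$, let $H_\cF(W)$ be the group of classes that are unramified outside $S\cup Q$ and satisfy (\ref{local}). Let $H'_\cF(W)$ be the subgroup of classes that vanish at $S$. The local Euler characteristic formula gives
$$\sum_{v\in S}\dim H^1(K_v,W)\le(2|S|+d)w\le\rho_0-w^2$$
when $\dim W\le w$. So if $\dim H_\cF(W)>\rho_0$, then both $H'_\cF(W)$ and $H'_\cF(W^*)$ have dimension at least $w^2$. For the second group we use the Greenberg--Wiles formula.

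Let $W$ run over the isomorphism classes of simple $G_K$-constituents of $B[\ell]\oplus B[\ell]^*$. Call $W$ \emph{large} if $\dim H'_\cF(W)\ge w^2$. For each large $W$, choose $\dim W$ classes in $H'_\cF(W)$ that are linearly independent over the field $\End_{G_K}(W)$. Together they map $G_N$ onto $\bigoplus W^{\dim W}$: the image is a submodule of a semisimple module, and if it were proper we would get a linear relation among the classes. Hence there is a trivial prime $q\notin Q$ such that evaluation at $\phi_q$ maps $H'_\cF(W)$ onto $W$ for every large $W$. Add $q$, with $b_q=1$.

If $\dim H_\cF(W)>\rho_0$, then $W$ and $W^*$ are both large. Reciprocity against $H'_\cF(W^*)$ shows that every $z\in H_{\cF'}(W)$ has $z(\tau_q)=0$, and hence $z(\phi_q)=0$. So $H_{\cF'}(W)$ is a proper subgroup of $H_\cF(W)$. If instead $\dim H_\cF(W)\le\rho_0$, then $\dim H_{\cF'}(W)\le\rho_0+w$.

After a number of steps bounded independently of $N$, we thus have $\dim H_\cF(W)\le\rho_0+w$ for all these $W$. The functor $H_\cF$ is left exact on modules, so
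$$\dim\Sel_\cF(B[\ell])\le\rho.$$

\smallskip
\emph{The remaining case: bounding the exponent.} All further $b_q$ will be divisible by $\ell$, so the last inequality persists. Put $a=k_\ell+2$, and for $j\ge a$ consider the $R$-module
$$U_j(\cF)=\ell^{j-a}\,\Sel_\cF(B[\ell^j]).$$

\emph{Claim:} if $\Sel_\cF(B[\ell^{j+a}])$ has an element of order $\ell^{j+a}$, we can add a prime $q$, with $b_q=\ell^j$, so that $U_{j+a}(\cF')$ is a proper subgroup of $U_j(\cF)$.

\emph{Proof of claim:} For some $\lambda$ there is a class $x$ of order $\ell^{j+a}$ in $\Sel_\cF(M)$, where $M=B[\ell^{j+a}]_\lambda$. Lemma \ref{euler}, at the levels $j+a$ and $j+a-1$, gives $y\in\Sel_\cF(M^*)$ of the same order. Some value of $y$ then pairs nontrivially with $B[\ell]_\lambda$.

The class $x_0=\ell^jx$ lies in $U_j(\cF)$ and has order $\ell^a$. By Lemma \ref{lattice}(ii), the values of the classes in $Rx_0$ generate a submodule containing $B[\ell]_\lambda$. By Lemma \ref{pair} and Chebotarev's theorem, there are $x_1\in Rx_0$ and a trivial prime $q\notin Q$ with $\langle x_1(\phi_q),y(\phi_q)\rangle\ne0$. Add $q$, with $b_q=\ell^j$.

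The Selmer group of $B[\ell^j]$ is unchanged, so $U_{j+a}(\cF')\subset U_j(\cF')=U_j(\cF)$. For $x'\in\Sel_{\cF'}(B[\ell^{j+a}])$, reciprocity with $y$ gives
$$0=\langle x'(\tau_q),y(\phi_q)\rangle=\langle\ell^jx'(\phi_q),y(\phi_q)\rangle.$$
Thus $x_1\notin U_{j+a}(\cF')$, and the claim follows.

Start with $j=a$, where $|U_a(\cF)|\le\ell^{a\rho}$, and apply the claim for $j=a,2a,3a,\dots$. It can be applied at most $a\rho$ times. We arrive at a modification and a level $j+a\le a(a\rho+2)\le2a^2\rho<J$ at which there is no element of order $\ell^{j+a}$. Then $\Sel_\cF(B[\ell^J])$ has at most $\rho$ generators and is killed by $\ell^{2a^2\rho}$. Its order is therefore at most $\ell^\mu$.
\end{proof}

\subsection{From a modification to a twist}

Take $\cF$ as in Proposition \ref{small}. We may assume $Q\ne\emptyset$, by adding a prime with $b_q=0$. Call a prime $q\notin S\cup Q$ \emph{silent} if $\Nm q\equiv1\pmod{\ell^N}$ and its Frobenius has no nonzero fixed vector on $B[\ell]$. At a silent prime, local duality and the Euler characteristic formula give $H^1(K_q,B[\ell^J])=0$.

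\begin{lemma}\label{global}
There are a finite set $P$ of silent primes and a homomorphism $\Psi:G_K\to\Z/\ell^N$, unramified outside $Q\cup P$ and locally trivial at $S$, with $\Psi(\phi_q)=1$ and $\Psi(\tau_q)=b_q$ for all $q\in Q$.
\end{lemma}

\begin{proof}
Consider the finite group of classes in $H^1(K,\mu_{\ell^N})$ that are unramified outside $S\cup Q$. By Poitou--Tate duality, arbitrary local characters at $S\cup Q$ can be realised as soon as each nonzero class $z$ in this group is locally nonzero at some prime of $P$.

Since $\sqrt{-1}\in K$, we have $H^1(K(\mu_{\ell^N})/K,\mu_{\ell^N})=0$. So $z(\sigma)\ne0$ for some $\sigma$ that fixes $\mu_{\ell^N}$. Replacing $\sigma$ by a power prime to $\ell$, we may assume that it is unipotent on $B[\ell]$. Neither $\gamma$ nor $\gamma\sigma$ has a nonzero fixed vector on $B[\ell]$, and $z$ is nonzero on one of them. Chebotarev's theorem gives the required silent prime.
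\end{proof}

We now finish the proof of Theorem \ref{twists}. Let $L/K$ be the extension cut out by $\Psi$. Its group $\Gamma$ is cyclic of order $\ell^N$; write $1+t$ for a generator. Put $M=B[\ell^J]$, $\Lambda=(\Z/\ell^J)[\Gamma]$ and
$$\cS=\Sel_{\ell^J}(\Res_{L/K}B)\subset H^1(K,M\otimes\Lambda).$$
No subquotient of $M\otimes\Lambda$ has $G_K$-invariants. Hence the $t^i$-torsion of $H^1(K,M\otimes\Lambda)$ is $H^1(K,M\otimes\Lambda[t^i])$.

In particular $\cS[t]\subset H^1(K,M)$. A class in $\cS[t]$ satisfies the local conditions of $\Sel_\cF(M)$ outside $Q$. Indeed the primes of $S$ split completely in $L$, the local cohomology vanishes at $P$, and $L/K$ is unramified elsewhere. Therefore
\begin{equation}\label{first}
v_\ell|\cS[t]|\le\mu+wJ|Q|.
\end{equation}

Next, $M\otimes\Lambda[t^2]$ is an extension of $M$ by $M$. The projection is multiplication by $t$, and the connecting map is the cup product with $\pm\Psi$. So a class $x\in t\cdot\cS[t^2]$ satisfies $\Psi\cup x=0$. At $q\in Q$ this equation is exactly (\ref{local}). Since $(t\cS)[t]=t\cdot\cS[t^2]$, we obtain
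$$(t\cS)[t]\subset\Sel_\cF(M).$$

Let $D$ be the Pontryagin dual of $t\cS$, regarded as a $\Z_\ell[t]$-module. Then $|D/tD|\le\ell^\mu$. Fitting ideals commute with base change, so the Fitting ideal of $D$ contains a polynomial $f$ with $v_\ell(f(0))\le\mu$.

For $1\le n\le N$, put $\varpi_n=\zeta_{\ell^n}-1$. If $v_\ell(f(\varpi_n))>\mu$, then the Newton polygon of $f$ has a side of slope $-v_\ell(\varpi_n)$. These slopes are distinct, each such side descends by a positive integer, and the total descent is at most $\mu$. Thus $v_\ell(f(\varpi_n))\le\mu$ for all but at most $\mu$ values of $n$.

The bound on $|Q|$ does not depend on $N$. Taking $N$ large, we can therefore choose $n\le N$ with $v_\ell(f(\varpi_n))\le\mu$ such that $e=\ell^{n-1}(\ell-1)$ satisfies
\begin{equation}\label{big}
\mu+wJ|Q|+w|Q|\le\min(\varepsilon,1)\,e.
\end{equation}
Let $\psi=\zeta_{\ell^n}^{\Psi}$ and $\Phi=\Phi_{\ell^n}(1+t)$. The group $\Sel_{\ell^J}(B_\psi)$ injects into $\cS[\Phi]$. Moreover
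$$|\cS[\Phi]|\le|\cS[t]|\cdot|D/\Phi D|\qquad\text{and}\qquad v_\ell|D/\Phi D|\le e\,v_\ell(f(\varpi_n)).$$
With (\ref{first}) and (\ref{big}) this gives
\begin{equation}\label{size}
v_\ell|\Sel_{\ell^J}(B_\psi)|\le\mu e+\mu+wJ|Q|\le(J-1)e.
\end{equation}
An element of order $\ell^J$ in a $\Z_\ell[\zeta_{\ell^n}]$-module generates a submodule of order greater than $\ell^{(J-1)e}$. So there is no such element in $\Sel_{\ell^J}(B_\psi)=\Sel_{\ell^\infty}(B_\psi)[\ell^J]$. It follows that $\Sel_{\ell^\infty}(B_\psi)=\Sel_{\ell^J}(B_\psi)$.

Finally, $B_\psi$ has good reduction outside $S_0\cup Q\cup P$. For $q\in Q\cup P$, the $\ell$-part of $c_q(B_\psi)$ divides $|B_\psi(K_q)[\ell^\infty]|$. This order is 1 for $q\in P$. For $q\in Q$, the decomposition group acts on $B_\psi[\ell^N]$ through $\psi$, with $\psi(\phi_q)=\zeta_{\ell^n}$. So the invariants are the $\varpi_n$-torsion, of order $\ell^w$. Combining this with (\ref{big}) and (\ref{size}) proves Theorem \ref{twists}. \qed

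\section{Computable periods of cusp forms}

Put $s=d/2$, and let
$$Y=\GL_2(K)\backslash\GL_2(\A_K)/\GL_2(\widehat{\mathcal O}_K)\,K_\infty^\times\,\mathrm U(2)^s.$$
Let $\Pi(K)$ be the finite set of everywhere unramified cuspidal automorphic representations of $\GL_2(\A_K)$ of weight 2, that is, cohomological for trivial coefficients. For $\pi\in\Pi(K)$, the eigenvalues of the Hecke operators $T_\fp$ and $S_\fp$ generate a number field $\Q(\pi)$. Each embedding $\sigma:\Q(\pi)\to\C$ gives a conjugate $\pi^\sigma\in\Pi(K)$. We use two standard facts (\cite{Ha}, \cite{Hi}).

- The generalised Hecke eigenspace of $\pi$ in $H_c^s(Y,\C)$ is a line, spanned by the class of a rapidly decreasing form $\omega_\pi$. The eigensystems in $H^s_c(Y,\C)$ that do not come from $\Pi(K)$ are sums of two Hecke characters. Those among them that occur in the image $H^s_!$ of $H^s_c$ in $H^s$ come from one-dimensional representations.

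- Let $\ff\ne1$ be an ideal prime to $2\Delta$. There are classes $Z_{\ff,x}$ in the Borel--Moore homology $H_s^{\mathrm{BM}}(Y,\Z)$, indexed by the ray classes $x$ modulo $\ff$, such that
\begin{equation}\label{birch}
\Big|\sum_x\chi(x)\int_{Z_{\ff,x}}\omega_\pi\Big|=c_\pi\,\Nm\ff^{1/2}\,|L(\pi\otimes\chi,\tfrac12)|
\end{equation}
for every finite order character $\chi$ of conductor $\ff$. Here $c_\pi>0$ is independent of $\ff$ and $\chi$.

The $Z_{\ff,x}$ are the usual modular symbols. They are the components of the proper map
$$K^\times\backslash\A_K^\times/U_\ff\,\mathrm U(1)^s\longrightarrow Y,\qquad y\mapsto\begin{pmatrix}y&0\\0&1\end{pmatrix}\begin{pmatrix}1&\xi\\0&1\end{pmatrix},$$
where $U_\ff$ is the group of unit ideles congruent to 1 modulo $\ff$, and $\xi_v$ generates $\ff_v^{-1}$ for $v\mid\ff$ and is zero otherwise. Formula (\ref{birch}) is Hecke's integral, and $\Nm\ff^{1/2}$ is the absolute value of a Gauss sum.

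\begin{prop}\label{period}
One can attach to each $\pi\in\Pi(K)$ a real number $\Omega(\pi)>0$ so that the following hold.

(i) Let $E\supset\Q(\pi)$ be a number field. Let $\eta,\psi$ be finite order characters with coprime conductors, whose product $\ff\ne1$ is prime to $2\Delta$. Then
$$\prod_{\sigma,\eta',\psi'}\frac{\Nm\ff^{1/2}\,|L(\pi^\sigma\otimes\eta'\psi',\frac12)|}{\Omega(\pi)}\in\Z,$$
where $\sigma$ runs over the embeddings $E\to\C$, and $\eta'$ and $\psi'$ run independently over the Galois conjugates of $\eta$ and $\psi$.

(ii) A positive lower bound for all the $\Omega(\pi)$ can be computed from $K$.
\end{prop}

\begin{proof}
Choose an eigenclass $\delta\in H_c^s(Y,\Q(\pi))$ for $\pi$ whose values on $H_s^{\mathrm{BM}}(Y,\Z)$ are algebraic integers. Its conjugate under $\sigma$ is proportional to $\omega_{\pi^\sigma}$. By (\ref{birch}), there is $\Omega_\sigma>0$ such that, for all $\ff$ and $\chi$ as above,
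\begin{equation}\label{omega}
\Nm\ff^{1/2}\,|L(\pi^\sigma\otimes\chi,\tfrac12)|=\Omega_\sigma\Big|\sum_x\chi(x)\,\sigma(\delta(Z_{\ff,x}))\Big|.
\end{equation}
Let $\Omega(\pi)$ be the geometric mean of the $\Omega_\sigma$. The product in (i) is the absolute value of the norm of
$$\sum_x\delta(Z_{\ff,x})\otimes\eta(x)\otimes\psi(x)\in\mathcal O_E\otimes\Z[\eta]\otimes\Z[\psi].$$
This proves (i).

For (ii), effective reduction theory \cite{GrS} presents $Y$ as the quotient of an explicit semialgebraic set by finitely many explicit identifications. The Hecke correspondences and the modular symbols are semialgebraic as well. By effective triangulation, we can compute $H_s^{\mathrm{BM}}(Y,\Z)$, the map $H_c^s(Y,\Q)\to H^s(Y,\Q)$, any Hecke operator, and any class $Z_{\ff,x}$.

The eigenvalues of $T_\fp$ have absolute value $\Nm\fp+1$ on one-dimensional representations, and smaller absolute value on cuspidal ones. So we can compute the cuspidal part of $H_!^s$. Now compute $T_\fp$ and $S_\fp$ for more and more $\fp$, until each joint eigenvalue that occurs in the cuspidal part has a one-dimensional generalised eigenspace in $H_c^s$. The first fact above ensures that this happens. We then have a class $\delta$ for every $\pi\in\Pi(K)$, and can compute all its Hecke eigenvalues.

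For each $\sigma$, search for a $\chi$ for which the sum in (\ref{omega}) is nonzero. The search ends, because a cusp form on $\GL_2$ has infinitely many finite order twists, unramified at any given finite set, with nonzero central value \cite{Ro}. The functional equation expresses this value as a rapidly convergent series, whose tail is bounded using the bound on the Hecke eigenvalues. So we can compute it, and hence $\Omega_\sigma$, to any precision.
\end{proof}

\section{Heights of modular abelian varieties}\label{heights}

An abelian variety $A/K$ of dimension $g$ is of \emph{$\GL_2$-type} if $\End_K(A)\otimes\Q$ contains a field $E$ of degree $g$. Suppose that $A$ has good reduction everywhere, and let $X^2-a_\fp X+b_\fp\in E[X]$ be the $E$-linear characteristic polynomial of Frobenius at $\fp$. We call $A$ \emph{modular} if, for some embedding $E\subset\C$, there is $\pi\in\Pi(K)$ with
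$$L(\pi,z-\tfrac12)=\prod_\fp(1-a_\fp\Nm\fp^{-z}+b_\fp\Nm\fp^{-2z})^{-1},$$
factor by factor. In that case $L(A,z)=\prod_{\sigma:E\to\C}L(\pi^\sigma,z-\frac12)$. For a surface with quaternionic multiplication, we take for $E$ any quadratic subfield of the quaternion algebra.

\begin{theorem}\label{height}
Assume (BSD). Let $A/K$ be of $\GL_2$-type and dimension $g$, with everywhere good reduction, and modular with associated representation $\pi$. Then
$$h(A)\le-\frac gd\log\Omega(\pi)+C_2\big(\log\max(3,h(A))\big)^2,$$
with $C_2$ computable from $K$ and $g$. In particular, $h(A)$ is bounded by a number computable from $K$ and $g$.
\end{theorem}

We normalise Faltings heights by the metric $\|\alpha\|^2=|\int\alpha\wedge\bar\alpha|$. Let $h_K(X)\ge h(X)$ be the height computed with the N\'eron model over $\mathcal O_K$. As $K$ is totally complex, the formula in (BSD) reads \cite{Ta}
\begin{equation}\label{bsd}
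L(X,1)=|\Delta|^{-\dim X/2}\exp(-d\,h_K(X))\,\frac{|\Sha(X)|\prod_vc_v(X)}{|X(K)|\,|X^\vee(K)|}.
\end{equation}

\begin{lemma}\label{htwist}
Let $\psi\neq1$ have $\ell$-power order and conductor $\ff_\psi$ prime to $\ell$, and let $B$ have good reduction at the primes dividing $\ff_\psi$. Then
$$d\,h_K(B_\psi)=e(\psi)\Big(d\,h_K(B)+\frac{\dim B}2\log\Nm\ff_\psi\Big).$$
\end{lemma}

\begin{proof}
For any $X$ we have $d(h_K(X)-h(X))=\sum_v\beta_v(X)\log\Nm v$. Here $\beta_v(X)$ is the normalised length of the cokernel of the map from the Lie algebra of the N\'eron model to that of a semistable model. It is unchanged by unramified base change, and by isogenies of degree prime to $v$.

Put $e=e(\psi)$. The variety $B_\psi$ becomes isomorphic to $B^e$ over the field $L$ cut out by $\psi$. So $h(B_\psi)=e\,h(B)$, and $\beta_v(B_\psi)=e\,\beta_v(B)$ for $v\nmid\ff_\psi$.

Let $v\mid\ff_\psi$, and let $L'$ be the subextension with $[L:L']=\ell$. There is an isogeny of $\ell$-power degree between $\Res_{L/K}B$ and $B_\psi\times\Res_{L'/K}B$. N\'eron models commute with restriction of scalars, so
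$$\beta_v(\Res_{L/K}B)=\tfrac12\dim B\cdot v(\mathrm{disc}(L/K)),$$
and likewise for $L'$. The quotient of the two discriminants is $\ff_\psi^e$, which gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Choose $p_1,p_2$ and $\eta$ as in Section \ref{sectwists}, depending only on $K$. Let $B$ be a prepared variety isogenous to $A_\eta$, so that $\dim B=8g$. Let $S_0$ be the set of primes dividing $2p_1p_2\Delta$. Consider the positive real number
$$r=\Omega(\pi)^{8g}\,\big(|\Delta|/\Nm\ff_\eta\big)^{4g}\exp(d\,h_K(B)).$$

Given $\ell$ and $\varepsilon$, take $\psi$ from Theorem \ref{twists}, and put $X=B_\psi$ and $e=e(\psi)$. Then $X(K)$ is finite. Also
$$L(X,z)=\prod_{\sigma,\eta',\psi'}L(\pi^\sigma\otimes\eta'\psi',z-\tfrac12),$$
a product of $8ge$ entire functions. At the primes dividing $\ff_\eta\ff_\psi$, the Euler factors on both sides are 1. By Proposition \ref{period}(i),
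$$|L(X,1)|=m\,\Omega(\pi)^{8ge}\,(\Nm\ff_\eta\,\Nm\ff_\psi)^{-4ge}$$
for an integer $m$. Comparing with (\ref{bsd}) and Lemma \ref{htwist}, we find that the powers of $\Nm\ff_\psi$ cancel, and that
$$m\,r^e=\frac{|\Sha(X)|\prod_vc_v(X)}{|X(K)|\,|X^\vee(K)|}.$$
In particular $m\ne0$, and a power of $r$ is rational. Thus $v_p(r)\in\Q$ is defined for every prime $p$, and $\log r=\sum_pv_p(r)\log p$.

We have $\Sha(X)[\ell^\infty]=\Sel_{\ell^\infty}(X)$. For $v\in S_0$ the character $\psi$ is locally trivial, so $c_v(X)=c_v(B)^e$. Theorem \ref{twists} therefore gives
$$v_\ell(r)\le\mu_\ell+\varepsilon+\sum_vv_\ell(c_v(B)).$$
The number $r$ depends neither on $\ell$ nor on $\varepsilon$. Letting $\varepsilon$ tend to 0 and summing over $\ell$, we get
\begin{equation}\label{logr}
\log r\le C_1(1+\log\kappa(B))^2+\sum_v\log c_v(B).
\end{equation}

The last sum involves only primes above $p_1p_2$. Over the field $K_\eta$ cut out by $\eta$, the variety $B$ has good reduction. Multiplication by 15 on $B$ factors through $\Res_{K_\eta/K}B$, whose N\'eron model has connected fibres. So the component groups of $B$ are killed by 15. As 15 is prime to $p_1p_2$, they are subquotients of $B[15]$, and $c_v(B)\le15^{16g}$.

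Finally, $|h(B)-8h(A)|\le\frac12\log\kappa(A_\eta)$. By (\ref{isog}), both $\log\kappa(A_\eta)$ and $\log\kappa(B)$ are at most a computable multiple of $\log\max(3,h(A))$. Since $h(B)\le h_K(B)$, the inequality of the theorem follows from (\ref{logr}) and the definition of $r$. The last assertion follows from Proposition \ref{period}(ii).
\end{proof}

\noindent{\bf Remark:} We never decide whether a given $\pi\in\Pi(K)$ comes from an abelian variety, or even from a Galois representation. Each $\pi$ supplies a bound that is valid if it does.

\section{Two reductions of effective finiteness to conjectures on $L$-functions}\label{reductions}

We first dispose of complex multiplication, by a standard argument.

\begin{lemma}\label{cm}
Given a number field $F$ and an integer $g$, one can compute a bound for the heights of the $g$-dimensional abelian varieties $A/F$ that have everywhere good reduction and potential complex multiplication.
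\end{lemma}

\begin{proof}
All endomorphisms of $A$ are defined over $F(A[3])$. By Hermite's theorem, this field lies in a computable Galois extension $F_1$ of $\Q$. So $F_1$ contains the reflex fields of the simple factors of $A$. A primitive CM type is the reflex of its reflex, so $F_1$ contains their CM fields too.

Construct one abelian variety for each of the finitely many CM types so obtained. Then $A$ is isogenous, over a field of computably bounded degree, to one of finitely many known products of these varieties. We conclude by applying (\ref{isog}) to these products.
\end{proof}

\subsection{Hyperelliptic curves}

\begin{theorem}\label{mordell}
There is an algorithm that, given a number field $F$ and a hyperelliptic curve $C/F$ of genus at least 2, always halts and outputs a finite subset of $C(F)$. If (BSD) and (Mod) hold, this subset is all of $C(F)$.
\end{theorem}

\begin{proof}
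Fix once and for all a connected fine Shimura curve $Z$ for the quaternion algebra over $\Q$ of discriminant 6, with full level 12 structure. Let $\mathcal A\to Z$ be its universal principally polarised abelian surface.

The curve $C_0:y^2=x^6-1$ is uniformised by a subgroup of finite index in the triangle group $(2,6,6)$ (see \cite[\S1]{Al}). That group is commensurable with the one uniformising $Z$ \cite{Tak}. Bogomolov and Tschinkel \cite{BT} prove that every hyperelliptic curve of genus at least 2 over $\overline\Q$ has a finite \'etale cover that maps onto $C_0$. Hence, over $\overline\Q$, there are a connected finite \'etale cover $C'\to C$ and a nonconstant map $\theta:C'\to Z$. We find them by searching.

By the theorems of Chevalley--Weil and Hermite, we can compute a number field $K\ni\sqrt{-1}$ over which these data, and all points of $C'$ above $C(F)$, are defined. Let $P$ be such a point, and put $A=\mathcal A_{\theta(P)}$.

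Since $A[12]$ is rational over $K$, the surface $A$ is semistable. The rational character group of the toric part of any reduction has dimension at most 2 and is a module over a quaternion division algebra, so it is zero. Thus $A$ has everywhere good reduction. If $A$ has potential complex multiplication, Lemma \ref{cm} bounds $h(A)$. Otherwise $A$ is modular by (Mod), and Theorem \ref{height} bounds $h(A)$. The computation of the two bounds uses no conjecture.

A bound for $h(\mathcal A_z)$ gives a computable bound for the Weil height of $z\in Z(K)$, by the explicit comparison of Faltings heights with theta heights \cite{Pa}. We list the points of $Z(K)$ below this bound and take their preimages in $C'$. We output those of their images in $C$ that are rational over $F$.
\end{proof}

\subsection{Totally real fields of any degree}

Over a totally real field, (Mod) can be replaced by effective potential modularity, as in \cite{Al}.

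\begin{theorem}\label{real}
Assume (BSD). Given a totally real field $F$, a finite set $S$ of its primes and an integer $g$, one can compute a bound for the heights of the $g$-dimensional abelian varieties $A/F$ of $\GL_2$-type that have good reduction outside $S$ and potentially good reduction at $S$.
\end{theorem}

\begin{proof}
For $v\in S$, the variety $A$ acquires good reduction over $F_v(A[12])$, which has bounded degree over $F_v$. By Krasner's lemma and weak approximation, we can compute a totally real extension of $F$ whose completions above $S$ contain all such fields. So we may assume that $A$ has everywhere good reduction.

By Lemma \ref{cm} we may also assume that $A$ has no potential complex multiplication. By Faltings' theorem, its two-dimensional representations $\rho_{A,\lambda}$ are then absolutely irreducible on every open subgroup. At each real place, complex conjugation acts $E$-linearly on $H_1(A(\C),\Q)$ and exchanges the two Hodge summands. Hence the $\rho_{A,\lambda}$ are totally odd, with all labelled Hodge--Tate weights equal to $\{0,1\}$.

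By \cite[Lemma 3.9]{Al}, we can compute a prime $p\ge7$ such that, for all these $A$ and all $\lambda\mid p$, the image of $\bar\rho_{A,\lambda}$ contains a conjugate of $\mathrm{SL}_2(\F_p)$. Using Hermite's theorem, list the totally odd representations $\bar\rho$ with this property that are unramified outside $p$ and have coefficients in a field of degree at most $g$ over $\F_p$.

Each such $\bar\rho$ arises from a Hilbert eigenform of parallel weight 2 over some totally real extension $F'/F$, linearly disjoint from the field cut out by $\bar\rho$ (\cite{Tay}, \cite{Sn}). We find $F'$ and the eigenform by searching. This is possible because eigenforms can be computed, and the congruence can be checked on finitely many primes by the effective Chebotarev theorem.

Suppose that $\bar\rho=\bar\rho_{A,\lambda}$. Over $F'$, the representation $\rho_{A,\lambda}$ is Barsotti--Tate above $p$, and its reduction is modular and absolutely irreducible over $F'(\zeta_p)$. For $p\ge7$ such a representation is modular (\cite{Ki}, \cite{BGG}). The corresponding form is everywhere unramified by local--global compatibility. Its base change to $K=F'(\sqrt{-1})$ is cuspidal, since $\rho_{A,\lambda}$ remains irreducible. So $A$ is modular over one of a computable finite list of fields $K$, and Theorem \ref{height} applies.
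\end{proof}

\noindent{\bf Remarks:}

- The proof of Theorem \ref{mordell} applies to every curve that has an \'etale cover dominating $C_0$. Poonen \cite{Po} gives many such curves that are not hyperelliptic.

- The restriction to $\GL_2$-type enters the proof of Theorem \ref{height} only through Proposition \ref{period}. For a general abelian variety we know of no computable period with respect to which the twisted central values are integral. This is why the method does not reach all curves.

\end{document}
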